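\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{fact}[lemma]{Fact}
\newtheorem*{remark}{Remark}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\swap}{\mathsf{swap}}
\newcommand{\stab}{\mathsf{Stab}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\bar}{\overline}

\begin{document}

\title{A Short Proof of the Inverse Theorem for $3$-Wise Correlations}
\author{Claude}
\date{Autonomous unpublished manuscript}
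\maketitle

\begin{abstract}
We give a short proof, with polynomial bounds, of the global and local inverse theorems of Bhangale, Khot, Liu and Minzer. Let $\mu$ be a pairwise-connected distribution on $\Sigma\times\Gamma\times\Phi$, and suppose that the $1$-bounded functions $f,g,h$ have correlation at least $\eps$ under $\mu^{\otimes n}$. We show that $f$ has correlation $(\eps/2)^{O_\mu(1)}$ with a function $L\cdot P$, where $\|L\|_2\le 1$, the degree of $L$ is $(2/\eps)^{O_\mu(1)}$, and $P$ is a product function of modulus one. The original bounds were doubly exponential for the correlation and exponential for the degree.

The proof constructs $P$ in a single pass over the coordinates. It needs no path tricks, no restriction inverse theorem and no direct product test. Apart from linear algebra and H\"older's inequality, its only external ingredient is hypercontractivity.
\end{abstract}

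\section{Introduction}

The study of satisfiable constraint satisfaction problems begun in~\cite{BKM1} leads to a basic question about product spaces. Fix finite alphabets $\Sigma,\Gamma,\Phi$ and a distribution $\mu$ on $\Sigma\times\Gamma\times\Phi$. If $f\colon\Sigma^n\to\bbC$, $g\colon\Gamma^n\to\bbC$ and $h\colon\Phi^n\to\bbC$ are $1$-bounded and
\begin{equation}\label{eq:corr}
\Big|\E_{(x,y,z)\sim\mu^{\otimes n}}[f(x)g(y)h(z)]\Big|\ge\eps>0,
\end{equation}
what structure must $f$ have? Degenerate cases, such as $x=y=z$, are excluded by the following condition.

\begin{definition}
The distribution $\mu$ is \emph{pairwise-connected} if the support of each of the marginals $\mu_{xy},\mu_{xz},\mu_{yz}$ forms a connected bipartite graph on the two corresponding alphabets.
\end{definition}

The question was first answered under stronger assumptions. Mossel~\cite{Mos} showed that $f$ correlates with a low-degree function when the support of $\mu$ is connected under changes of a single entry. Bhangale, Khot and Minzer reached the same conclusion when $\mu$ has no Abelian embedding~\cite{BKM2}. They then treated pairwise-connected distributions with no embedding into $\mathbb{Z}$, where the low-degree function has to be multiplied by a character~\cite{BKM4}. Finally, Bhangale, Khot, Liu and Minzer~\cite{BKLM} settled the general pairwise-connected case, with product functions in place of characters. See~\cite{Min} for a survey.

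\paragraph{The cost of passing through restrictions:} the proof in~\cite{BKLM} first finds product functions that correlate with random restrictions of $f$. This takes an induction on $\eps$, each step of which is itself an iteration of restrictions and singular value decompositions. Different restrictions yield different product functions, and these are then glued together by list decoding, dimension reduction and a direct product test. We avoid both stages by constructing one global product function from the start.

\subsection{Main Results}

Norms and inner products of functions on $\Sigma^n$ are taken with respect to $\mu_x^{\otimes n}$. A function has \emph{degree} at most $d$ if it is a sum of functions of at most $d$ coordinates each. A \emph{unimodular product function} is a function $P(x)=\prod_{i=1}^nP_i(x_i)$ with $|P_i(a)|=1$ for all $i$ and $a$.

\subsubsection{The Global Inverse Theorem}

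The following is the main theorem of~\cite{BKLM}, with improved bounds.

\begin{theorem}\label{thm:global}
For every $\alpha>0$ there is $C>0$ with the following property. Let $\mu$ be a pairwise-connected distribution whose atoms have probability at least $\alpha$, and let $f,g,h$ be $1$-bounded functions satisfying~\eqref{eq:corr}. Then there are a unimodular product function $P$ and a function $L\colon\Sigma^n\to\bbC$ of degree at most $(2/\eps)^C$, with $\|L\|_2\le1$, such that
\[
|\ip{f}{L\cdot P}|\ge(\eps/2)^C.
\]
\end{theorem}

\subsubsection{The Local Inverse Theorem}

The same argument gives the local theorem, with one product function serving all restrictions. We write $I\sim_p[n]$ for a random set that contains each element independently with probability $p$, and $\bar I=[n]\setminus I$. The function $f_{I\to z}$ is obtained from $f$ by fixing the coordinates in $I$ to $z$.

\begin{theorem}\label{thm:local}
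In the setting of Theorem~\ref{thm:global}, for a suitable $C=C(\alpha)$, there is a unimodular product function $\prod_iP_i$ such that the following holds for all $0<\delta\le(\eps/2)^C$. Write $\mu_x=(1-\delta)\nu+\delta U$, with $U$ uniform on $\Sigma$. Then
\[
\Pr_{I\sim_{1-\delta}[n],\ z\sim\nu^I}\bigg[\Big|\E_{x\sim U^{\bar I}}\Big[f_{I\to z}(x)\prod_{i\in\bar I}\bar{P_i(x_i)}\Big]\Big|\ge\delta\bigg]\ge\delta.
\]
\end{theorem}

\begin{remark}
Theorems~1 and~2 of~\cite{BKLM} give degree $\exp(\eps^{-O_\alpha(1)})$, global correlation $\exp(-\exp(\eps^{-O_\alpha(1)}))$ and local correlation $\exp(-\eps^{-O_\alpha(1)})$. That paper leaves open whether the two correlations can be polynomial in $\eps$. The theorems above show that they can.
\end{remark}

\subsection{An Application to Direct Sum Testing}

Let $p$ be a prime and $f\colon\Sigma^n\to\F_p$. The \emph{diamond test} picks $x,x'\in\Sigma^n$ uniformly and forms $\tilde x,\tilde x'$ by exchanging $x_i$ with $x_i'$ with probability $1/2$, independently for each $i$. It accepts if $f(x)+f(x')=f(\tilde x)+f(\tilde x')$. We recover~\cite[Theorem~4]{BKLM} with polynomial bounds that do not depend on $\Sigma$ or $p$.

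\begin{theorem}\label{thm:sum}
Suppose that $f$ passes the diamond test with probability at least $1/p+\eps$, and let $\omega$ be a primitive $p$-th root of unity. Then, with respect to the uniform measure, there are $j\in\F_p\setminus\{0\}$, a unimodular product function $P$, and a function $L$ of degree $O(\eps^{-3}\log(2/\eps))$ with $\|L\|_2\le1$, such that $|\ip{\omega^{jf}}{L\cdot P}|\ge\eps/3$.
\end{theorem}

\subsection{The Biased Swap Norm}

We work with the swap norm of~\cite{BKLM}, but let the swapping probability vary. Let $\pi$ be a distribution of full support on $\Sigma$ and put $V=L^2(\Sigma,\pi)$, so that $V^{\otimes n}=L^2(\Sigma^n,\pi^{\otimes n})$. Whenever $\mu$ is present, $\pi=\mu_x$.

\begin{definition}\label{def:swap}
Let $0<s\le1/2$. Sample $x,x'\sim\pi^{\otimes n}$ and $S\sim_s[n]$ independently, and obtain $(\tilde x,\tilde x')$ from $(x,x')$ by exchanging $x_i$ with $x_i'$ for all $i\in S$. Set
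\[
\swap_s(f_1,f_2,f_3,f_4)=\E\Big[f_1(x)f_2(x')\bar{f_3(\tilde x)f_4(\tilde x')}\Big].
\]
We abbreviate $\swap_s(f,w)=\swap_s(f,w,f,w)$ and $\swap_s(f)=\swap_s(f,f,f,f)$.
\end{definition}

For a unit vector $u\in V$, let $Q_u$ be the orthogonal projection onto $u^\perp$. When $u$ is the constant function $\mathbf 1$, the operator $\Id-\delta Q_u$ is the usual noise operator with noise rate $\delta$. For general $u$ it is a noise operator ``centered at $u$''. The heart of this paper is that a function with large swap norm is noise stable around some choice of centers.

\begin{theorem}\label{thm:swap}
Let $0<s\le1/2$, and let $f\colon\Sigma^n\to\bbC$ satisfy $\|f\|_2\le1$ and $\swap_s(f)\ge\gamma>0$. Put $\delta=s\gamma^3/16$. Then there are unit vectors $u_1,\dots,u_n\in V$ such that
\[
\Big\langle\Big(\bigotimes_{i=1}^n(\Id-\delta Q_{u_i})\Big)f,\ f\Big\rangle\ge\frac\gamma2.
\]
\end{theorem}

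\subsection{Related Works}

The closest work is~\cite{BKLM}, which contains the only earlier proof of the qualitative statements known to us. We use none of its results, but we borrow several of its ideas. These are the swap norm and the plan of reducing to it, the properties in Lemma~\ref{lem:basic}, and the use of one-coordinate singular value decompositions to pick the factors of the product function. The two alternatives in Lemma~\ref{lem:gain}, a single singular vector or a combination with random phases, come from the proof of~\cite[Lemma~5.4]{BKLM}, where they are applied across a large random cut. Our Lemma~\ref{lem:decorr} is a relative of the small-set expansion argument in~\cite[Section~7.3]{BKLM}. The main new ingredients are Lemma~\ref{lem:loss} and the potential argument that it makes possible, together with the direct reduction in Section~\ref{sec:toswap}.

For a unit vector $f$, the quantity $\swap_{1/2}(f)$ is the acceptance probability of the quantum product test analyzed by Harrow and Montanaro~\cite{HM}. Lemma~\ref{lem:gauss} is the known separability of that test, which they also use. Soleimanifar and Wright~\cite{SW} analyzed the test one coordinate at a time, and Beckey, Jeronimo and Wu~\cite{BJW} found its exact soundness curve. These results concern the overlap with a product vector, for which there is no dimension-free lower bound once the acceptance probability drops to $1/2$. Paying for rounding errors with a bounded potential is a familiar theme; see for instance the product-state approximations of Brand\~ao and Harrow~\cite{BH}.

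\subsection{Preliminaries}

\paragraph{Operators.} For self-adjoint operators, $A\preceq B$ means that $B-A$ is positive semidefinite. This relation is preserved by tensoring with a positive semidefinite operator. Changing one factor at a time, we get
\begin{equation}\label{eq:tensor}
0\preceq A_i\preceq B_i\ \text{ for all }i\qquad\Longrightarrow\qquad\bigotimes_iA_i\preceq\bigotimes_iB_i.
\end{equation}
A random pair $(x,x')\in\Sigma^2$ with both marginals $\pi$ defines an operator $A$ on $V$ by $\ip{A\phi}{\psi}=\E[\phi(x)\bar{\psi(x')}]$. Taking $n$ independent copies of the pair gives the operator $A^{\otimes n}$.

\paragraph{Noise.} We call $x,x'\in\Sigma^n$ \emph{$\rho$-correlated}, and write $x\sim_\rho x'$, if independently in each coordinate they are the same sample from $\pi$ with probability $\rho$, and independent samples otherwise. The corresponding operator is $T_\rho^{\otimes n}$, where $T_\rho=\Id-(1-\rho)Q_{\mathbf 1}$. Expanding $F$ in a product basis containing $\mathbf 1$ gives
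\[
\stab_\rho(F):=\ip{T_\rho^{\otimes n}F}{F}=\sum_k\rho^k\|F^{=k}\|_2^2,
\]
where $F=\sum_kF^{=k}$ is the orthogonal decomposition of $F$ by degree.

\begin{fact}[{General Hypercontractivity Theorem, \cite[Chapter~10]{OD}}]\label{fact:hyper}
Suppose that $\pi(a)\ge\alpha$ for all $a\in\Sigma$. If $q>2$ and $0\le r\le(q-1)^{-1/2}\alpha^{1/2-1/q}$, then $\|T_r^{\otimes n}\phi\|_2\le\|\phi\|_{q/(q-1)}$ for all $n$ and all $\phi\colon\Sigma^n\to\mathbb{R}$.
\end{fact}

The upper bound on $r$ tends to $1$ as $q\to2$. So for any $\rho\in(0,1)$ we may choose $q=q(\alpha,\rho)>2$ for which $r=\sqrt\rho$ is allowed. Put $\theta=1-2/q\in(0,1)$. By H\"older's inequality,
\begin{equation}\label{eq:sse}
\stab_\rho(\phi)=\|T_{\sqrt\rho}^{\otimes n}\phi\|_2^2\le\|\phi\|_{q/(q-1)}^2\le\|\phi\|_1^{2\theta}\,\|\phi\|_2^{2(1-\theta)}.
\end{equation}

\section{Proof Overview}

\subsection{Reducing to the Swap Norm}

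The first step, carried out in Section~\ref{sec:properties}, shows that $f$ itself has a large biased swap norm.

\begin{theorem}\label{thm:toswap}
In the setting of Theorem~\ref{thm:global} with $\alpha\le1/2$, we have $\swap_{\alpha^2/4}(f)\ge\eps^{C_0}$, where $C_0$ depends only on $\alpha$.
\end{theorem}

Reveal $y$ on a set $S$ and $z$ on its complement. Then $g$ depends only on the coordinates outside $S$, and $h$ only on those inside $S$, so Cauchy--Schwarz removes both functions. What remains is a swap expectation for $f$ in which $x$ and $x'$ are correlated. Hypercontractivity makes them independent at a polynomial cost.

\subsection{One Pass over the Coordinates}

To prove Theorem~\ref{thm:swap} in Section~\ref{sec:inverse}, we treat the two arguments of $\swap_s(f,f)$ differently. The second one becomes a \emph{witness} $w$, a unit vector that loses one variable in each step. At coordinate $i$ we take $u_i$ to be the top singular vector of the witness in that coordinate. We then replace the swap at $i$ by the operator $\Id-\delta Q_{u_i}$, acting on $f$ alone.

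Suppose that the top singular value is $\sqrt{1-\eta}$. The replacement lowers the swap inner product of $f$ and $w$ by at most $2\delta\eta$. On the other hand, the variable can be removed from $w$ in such a way that $\swap_s(w)$ grows by a factor $1+s\eta$. Both effects are linear in $\eta$, and only the loss carries the factor $\delta$. For small $\delta$, a weighted sum of the two quantities therefore never decreases. Since the $u_i$ are read off from the witness and not from restrictions of $f$, there is nothing to glue at the end.

\subsection{Getting Unimodular Functions}

When $f$ is bounded, the conclusion of Theorem~\ref{thm:swap} forces the functions $|u_i|$ to be close to $1$ in aggregate. In Section~\ref{sec:round} we use this to replace each $u_i$ by its phase $P_i$. The outcome is that $f\bar P$ is noise stable in the usual sense, and Section~\ref{sec:final} deduces the main results from this.

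\section{The Biased Swap Norm and Its Properties}\label{sec:properties}

\subsection{Positivity}

Let $R$ be the flip $v\otimes v'\mapsto v'\otimes v$ on $V\otimes V$, and put $K_s=(1-s)\Id+sR$. Its eigenvalues lie in $\{1,1-2s\}$, so $0\preceq K_s\preceq\Id$. Identify functions of $(x,x')\in\Sigma^n\times\Sigma^n$ with $(V\otimes V)^{\otimes n}$ by pairing $x_i$ with $x_i'$. Then
\begin{equation}\label{eq:K}
\swap_s(f_1,f_2,f_3,f_4)=\ip{f_1\otimes f_2}{K_s^{\otimes n}(f_3\otimes f_4)}.
\end{equation}
We allow $n=0$, in which case functions are scalars and $\swap_s(f,w)=|f|^2|w|^2$.

\begin{lemma}\label{lem:basic}
For all $f,w\colon\Sigma^n\to\bbC$:
\begin{enumerate}
\item $0\le\swap_s(f,w)\le\|f\|_2^2\|w\|_2^2$;
\item $\swap_s(f,w,w,f)\ge0$;
\item $\swap_s(f,w)\le\|f\|_2^2\,\swap_s(w)^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first item follows from~\eqref{eq:K}. For $S\subseteq[n]$ and $a,a'\in\Sigma^S$, let $M_{f,w}(a,a')=\E_{b\sim\pi^{\bar S}}[f(a,b)\bar{w(a',b)}]$. Definition~\ref{def:swap} then reads
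\[
\swap_s(f_1,f_2,f_3,f_4)=\E_{S\sim_s[n]}\ \E_{a,a'\sim\pi^S}\Big[M_{f_1,f_3}(a,a')\,\bar{M_{f_4,f_2}(a,a')}\Big].
\]
Hence $\swap_s(f,w,w,f)=\E|M_{f,w}|^2\ge0$. By Cauchy--Schwarz, $\swap_s(f,w)^2\le\swap_s(f)\swap_s(w)$, and the third item follows from the first.
\end{proof}

The next lemma writes $\swap_{1/2}(f,w)$ as an inner product of \emph{nonnegative} functions. This is what will let us apply hypercontractivity to it.

\begin{lemma}\label{lem:gauss}
There is a random function $G\colon\Sigma^n\to\bbC$ such that for all $f,w\colon\Sigma^n\to\bbC$,
\[
\swap_{1/2}(f,w)=\E_G\big[|\ip fG|^2\,|\ip wG|^2\big].
\]
\end{lemma}

\begin{proof}
Let $(e_j)$ be an orthonormal basis of $V$ and let $G_1=2^{-1/4}\sum_j\xi_je_j$, where the $\xi_j$ are independent standard complex Gaussians. We have $\E[\bar{\xi_j\xi_k}\,\xi_l\xi_m]=1_{(j,k)=(l,m)}+1_{(j,k)=(m,l)}$. Thus the operator $v\mapsto\ip{v}{G_1\otimes G_1}\,G_1\otimes G_1$ has expectation $(\Id+R)/2=K_{1/2}$. Take $G$ to be the tensor product of $n$ independent copies of $G_1$, and use~\eqref{eq:K}.
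\end{proof}

\begin{lemma}\label{lem:decorr}
Suppose that $\pi(a)\ge\alpha$ for all $a$, let $\rho\in(0,1)$, and let $\theta=\theta(\alpha,\rho)$ be as in~\eqref{eq:sse}. For every $1$-bounded $f\colon\Sigma^n\to\bbC$ and every $I\subseteq[n]$,
\[
\E_{z\sim_\rho z'}\big[\swap_{1/2}(f_{I\to z},f_{I\to z'})\big]\le\Big(\E_{z,z'\sim\pi^I}\big[\swap_{1/2}(f_{I\to z},f_{I\to z'})\big]\Big)^\theta,
\]
where $z$ and $z'$ are independent on the right.
\end{lemma}

\begin{proof}
Take $G$ from Lemma~\ref{lem:gauss} on the coordinates $\bar I$, and put $\phi_G(z)=|\ip{f_{I\to z}}{G}|^2$. The left-hand side equals $\E_G\stab_\rho(\phi_G)$. By~\eqref{eq:sse} and H\"older's inequality, it is at most
\[
\Big(\E_G\|\phi_G\|_1^2\Big)^\theta\Big(\E_G\|\phi_G\|_2^2\Big)^{1-\theta}.
\]
Since $\phi_G\ge0$, we have $\|\phi_G\|_1^2=\E_{z,z'}[\phi_G(z)\phi_G(z')]$, so the first factor is the right-hand side of the lemma. The second is at most $1$, because $\E_G\|\phi_G\|_2^2=\E_z\swap_{1/2}(f_{I\to z})\le1$.
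\end{proof}

\subsection{From 3-Wise Correlation to the Swap Norm}\label{sec:toswap}

In this subsection $\mu$ is as in Theorem~\ref{thm:toswap}, and $\kappa=\alpha^2$. Every symbol appears in some atom, so $\pi(a)\ge\alpha$ for all $a\in\Sigma$. Let $A_y$ be the operator of the pair $(x,x')$ obtained by sampling $y\sim\mu_y$ and then two independent copies of $x$ given $y$. Define $A_z$ in the same way. Connectivity gives the following standard spectral gap.

\begin{lemma}\label{lem:gap}
We have $0\preceq A_y\preceq T_{1-\kappa}$ and $0\preceq A_z\preceq T_{1-\kappa}$.
\end{lemma}

\begin{proof}
Let $\phi\in V$, $\psi(y)=\E[\phi(x)\mid y]$ and $\mathcal E=\E|\phi(x)-\psi(y)|^2$. Then $\ip{A_y\phi}\phi=\E|\psi(y)|^2=\|\phi\|_2^2-\mathcal E$, and in particular $A_y\succeq0$. Any $a,a'\in\Sigma$ are joined by a simple path in the support of $\mu_{xy}$, and each edge has probability at least $\alpha$. Summing along the path,
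\[
|\phi(a)-\phi(a')|\le\alpha^{-1}\E|\phi(x)-\psi(y)|\le\alpha^{-1}\sqrt{\mathcal E}.
\]
Hence $\mathcal E\ge\kappa\Var_\pi(\phi)$, which says that $A_y\preceq T_{1-\kappa}$. The proof for $A_z$ is the same.
\end{proof}

\begin{lemma}\label{lem:cut}
Let $f,g,h$ be $1$-bounded functions satisfying~\eqref{eq:corr}, and let $S\subseteq[n]$ be arbitrary. Sample $x\sim_{1-\kappa}x'$, and obtain $(\tilde x,\tilde x')$ by exchanging the coordinates in $S$. Then
\[
\E\Big[f(x)f(x')\bar{f(\tilde x)f(\tilde x')}\Big]\ge\eps^4.
\]
\end{lemma}

\begin{proof}
Sample $(x,y,z)\sim\mu^{\otimes n}$ and condition on $(y_S,z_{\bar S})$. Now $X=(x_S,z_S)$ and $Y=(x_{\bar S},y_{\bar S})$ are independent, $h$ is a function of $X$, and $g$ is a function of $Y$. Let $X'$ be an independent copy of $X$ under this conditioning. Two applications of Cauchy--Schwarz give
\[
\Big|\E_{X,Y}[f(X,Y)g(Y)h(X)]\Big|^4
\le\Big(\E_Y\big|\E_X[f(X,Y)h(X)]\big|^2\Big)^2
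\le\E_{X,X'}\Big|\E_Y\big[f(X,Y)\bar{f(X',Y)}\big]\Big|^2.
\]
Expand the square and average over $(y_S,z_{\bar S})$. By Jensen's inequality,
\begin{equation}\label{eq:box}
\eps^4\le\E_{(a,a')}\ \E_{(b,b')}\Big[f(a,b)f(a',b')\bar{f(a',b)f(a,b')}\Big].
\end{equation}
Here the pair $a,a'\in\Sigma^S$ has operator $A_y^{\otimes S}$, the pair $b,b'\in\Sigma^{\bar S}$ has operator $A_z^{\otimes\bar S}$, and the two pairs are independent.

For fixed $(a,a')$, the expectation over $(b,b')$ is $\ip{A_z^{\otimes\bar S}D}{D}$, where $D(b)=f(a,b)\bar{f(a',b)}$. By Lemma~\ref{lem:gap} and~\eqref{eq:tensor}, it does not decrease if we take $b\sim_{1-\kappa}b'$ instead. Having done so, fix $(b,b')$. The expectation over $(a,a')$ is $\ip{A_y^{\otimes S}D'}{D'}$, where $D'(a)=f(a,b)\bar{f(a,b')}$, so we may likewise take $a\sim_{1-\kappa}a'$. After these two changes, \eqref{eq:box} is the claimed inequality.
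\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:toswap}]
Average Lemma~\ref{lem:cut} over $S\sim_{1/4}[n]$. In the resulting experiment, each coordinate independently holds:
\begin{itemize}
\item one common sample, on which an exchange has no effect, with probability $1-\kappa$;
\item two independent samples that are not exchanged, with probability $3\kappa/4$;
\item two independent samples that are exchanged, with probability $\kappa/4$.
\end{itemize}
The same experiment can be run as follows. Let $\rho=(1-\kappa)/(1-\kappa/2)\in(0,1)$ and sample $I\sim_{1-\kappa/2}[n]$. On $I$, take $\rho$-correlated samples and do not exchange them. Outside $I$, take independent samples and exchange each pair with probability $1/2$. By Lemma~\ref{lem:decorr} and the concavity of $t\mapsto t^\theta$,
\[
\eps^4\le\E_I\ \E_{z\sim_\rho z'}\swap_{1/2}(f_{I\to z},f_{I\to z'})
\le\Big(\E_I\ \E_{z,z'\sim\pi^I}\swap_{1/2}(f_{I\to z},f_{I\to z'})\Big)^\theta.
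\]
In the last expectation all samples are independent, and each coordinate is exchanged with probability $\kappa/4$. It therefore equals $\swap_{\kappa/4}(f)$, and the theorem holds with $C_0=4/\theta$.
\end{proof}

\section{Proof of Theorem~\ref{thm:swap}: One Pass over the Coordinates}\label{sec:inverse}

Throughout this section $s\in(0,1/2]$ is fixed, and we write $\swap$ for $\swap_s$.

\subsection{Removing a Single Coordinate}

Let $m\ge1$ and let $w\colon\Sigma^m\to\bbC$ have $\|w\|_2=1$. Take its singular value decomposition with respect to the first coordinate,
\[
w=\sum_j\lambda_j\,e_j\otimes h_j,\qquad\lambda_1\ge\lambda_2\ge\dots>0,\qquad\sum_j\lambda_j^2=1,
\]
where the $e_j\in V$ are orthonormal and so are the $h_j\in V^{\otimes(m-1)}$. Put
\[
u=e_1\qquad\text{and}\qquad\eta=1-\lambda_1^2.
\]
Call a random unit vector $w'\in V^{\otimes(m-1)}$ a \emph{successor} of $w$ if, for every operator $B$ on $V^{\otimes(m-1)}$,
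\begin{equation}\label{eq:succ}
\E\ip{Bw'}{w'}=\sum_j\lambda_j^2\ip{Bh_j}{h_j}=\E_{b\sim\pi}\ip{Bw_{1\to b}}{w_{1\to b}}.
\end{equation}
The second equality always holds, by the orthonormality of the $e_j$. Thus a successor behaves like a random restriction of $w$ in all quadratic statistics. The swap norm is quartic, which leaves room to increase it.

\begin{lemma}[The gain]\label{lem:gain}
There is a successor $w'$ of $w$ with $\E\swap(w')\ge(1+s\eta)\swap(w)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:basic}, the following three numbers are nonnegative:
\[
D=\sum_j\lambda_j^4\swap(h_j),\qquad
O_1=\sum_{j\ne k}\lambda_j^2\lambda_k^2\swap(h_j,h_k,h_j,h_k),\qquad
O_2=\sum_{j\ne k}\lambda_j^2\lambda_k^2\swap(h_j,h_k,h_k,h_j).
\]
Expand~\eqref{eq:K} using $K_s(e_j\otimes e_k)=(1-s)\,e_j\otimes e_k+s\,e_k\otimes e_j$. As $s\le1-s$, this gives
\begin{equation}\label{eq:expand}
\swap(w)=D+(1-s)O_1+sO_2\le sD+(1-s)(D+O_1+O_2).
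\end{equation}
Now consider two random unit vectors, both of which satisfy~\eqref{eq:succ}.
\begin{enumerate}
\item Let $w'=h_j$ with probability $\lambda_j^2$. Then $\E\swap(w')=\sum_j\lambda_j^2\swap(h_j)\ge D/(1-\eta)$.
\item Let $w'=\sum_j\beta_j\lambda_jh_j$, where the $\beta_j$ are independent and uniform on the unit circle. The moment $\E[\beta_j\beta_k\bar{\beta_{j'}\beta_{k'}}]$ is $1$ if $(j',k')$ is $(j,k)$ or $(k,j)$, and is $0$ otherwise. Hence $\E\swap(w')=D+O_1+O_2$.
\end{enumerate}
Let $M$ be the larger of the two expectations. By~\eqref{eq:expand},
\[
\swap(w)\le s(1-\eta)M+(1-s)M=(1-s\eta)M,
\]
and so $M\ge(1+s\eta)\swap(w)$.
\end{proof}

The next lemma trades the swap in the first coordinate for noise centered at $u$.

\begin{lemma}[The loss]\label{lem:loss}
Let $w'$ be any successor of $w$, and let $0\le\delta\le s/4$. Given $F\colon\Sigma^m\to\bbC$, let $F'$ be the result of applying $(\Id-\delta Q_u)^{1/2}$ to the first coordinate of $F$. Then
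\[
\E_{w'}\ \E_{a\sim\pi}\swap(F'_{1\to a},w')\ge\swap(F,w)-2\delta\eta\|F\|_2^2.
\]
\end{lemma}

\begin{proof}
On $V\otimes V$, let $Q^{(1)}=Q_u\otimes\Id$ and $Q^{(2)}=\Id\otimes Q_u$. Since $Q^{(1)}R=RQ^{(2)}$, every $v\in V\otimes V$ satisfies
\[
\|Q^{(1)}v\|_2\le\|Q^{(1)}Rv\|_2+\|v-Rv\|_2=\|Q^{(2)}v\|_2+\|v-Rv\|_2.
\]
Squaring, and using $\|v-Rv\|_2^2=2\ip{(\Id-R)v}{v}$, we get $Q^{(1)}\preceq2Q^{(2)}+4(\Id-R)$. Therefore
\[
K_s=\Id-s(\Id-R)\preceq\Id-4\delta(\Id-R)\preceq(\Id-\delta Q^{(1)})+2\delta Q^{(2)}.
\]
Tensor this with $K'=K_s^{\otimes(m-1)}$. As $0\preceq K'\preceq\Id$,
\[
K_s^{\otimes m}\preceq(\Id-\delta Q^{(1)})\otimes K'+2\delta\,Q^{(2)}\otimes\Id.
\]
Evaluate the quadratic forms of both sides at $F\otimes w$. Applying $Q_u$ to the first coordinate of $w$ leaves a vector of squared norm $\sum_{j>1}\lambda_j^2=\eta$, so
\begin{align*}
\swap(F,w)&\le\ip{F'\otimes w}{(\Id\otimes K')(F'\otimes w)}+2\delta\eta\|F\|_2^2\\
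&=\E_{a,b\sim\pi}\swap(F'_{1\to a},w_{1\to b})+2\delta\eta\|F\|_2^2.
\end{align*}
For fixed $a$, the map $v\mapsto\swap(F'_{1\to a},v)$ has the form $\ip{Bv}{v}$. By~\eqref{eq:succ}, we may replace the average over $w_{1\to b}$ by the average over $w'$.
\end{proof}

\subsection{The Potential Argument}

\begin{proof}[Proof of Theorem~\ref{thm:swap}]
By Lemma~\ref{lem:basic} we have $\gamma\le1$, so $\delta=s\gamma^3/16\le s/4$. After $k$ steps we will have chosen unit vectors $u_1,\dots,u_k\in V$ and a function $w_k$ of the coordinates $k+1,\dots,n$ with $\|w_k\|_2=1$. Let $f_k$ be obtained from $f$ by applying $(\Id-\delta Q_{u_i})^{1/2}$ to coordinate $i$ for each $i\le k$, and note that $\|f_k\|_2\le1$. Define
\[
H_k=\E_{z\sim\pi^{\otimes k}}\swap\big((f_k)_{[k]\to z},w_k\big)
\qquad\text{and}\qquad
\Psi_k=H_k+\frac\gamma2\,\swap(w_k).
\]
We maintain the invariant $\Psi_k\ge\gamma$. It holds for $k=0$ with $w_0=f/\|f\|_2$, since $H_0=\swap(f)/\|f\|_2^2\ge\gamma$.

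Lemma~\ref{lem:basic} gives $\swap(w_k)\le1$ and $H_k\le\|f_k\|_2^2\,\swap(w_k)^{1/2}$. So the invariant implies
\begin{equation}\label{eq:inv}
H_k\ge\gamma/2\qquad\text{and}\qquad\swap(w_k)\ge\gamma^2/4.
\end{equation}

Suppose that the invariant holds for some $k<n$. Let $u$ and $\eta$ be associated with $w=w_k$ as above, and let $w'$ be the successor from Lemma~\ref{lem:gain}. Set $u_{k+1}=u$ and $w_{k+1}=w'$. These choices do not depend on $z$. We may therefore apply Lemma~\ref{lem:loss} to each $F=(f_k)_{[k]\to z}$ and average over $z$, which gives $\E_{w'}H_{k+1}\ge H_k-2\delta\eta$. Together with Lemma~\ref{lem:gain} and~\eqref{eq:inv}, this yields
\[
\E_{w'}\Psi_{k+1}-\Psi_k\ \ge\ -2\delta\eta+\frac\gamma2\cdot s\eta\cdot\frac{\gamma^2}4\ =\ 0.
\]
Fix an outcome of $w'$ for which $\Psi_{k+1}\ge\gamma$, and continue.

After $n$ steps, $w_n$ is a scalar of modulus one. By~\eqref{eq:inv},
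\[
\frac\gamma2\le H_n=\|f_n\|_2^2=\Big\langle\Big(\bigotimes_{i=1}^n(\Id-\delta Q_{u_i})\Big)f,\ f\Big\rangle.\qedhere
\]
\end{proof}

\section{Passing to Unimodular Product Functions}\label{sec:round}

We now use the boundedness of $f$ to replace each center by its phase.

\begin{lemma}\label{lem:round}
Let $f\colon\Sigma^n\to\bbC$ be $1$-bounded, let $u_1,\dots,u_n\in V$ be unit vectors, and let $\delta\in[0,1]$. Put $\Lambda=\ip{(\bigotimes_i(\Id-\delta Q_{u_i}))f}{f}$. Then there is a unimodular product function $P$ with $\stab_{1-\delta/4}(f\bar P)\ge\Lambda^2$.
\end{lemma}

\begin{proof}
Write $u_i=|u_i|P_i$ with $|P_i|=1$ everywhere, and let $P(x)=\prod_iP_i(x_i)$. Since $\ip{u_i}{P_i}=\|u_i\|_1$, we have
\[
t_i:=\|Q_{P_i}u_i\|_2^2=1-\|u_i\|_1^2.
\]
The operator $\Id-\delta Q_{u_i}$ is the average of the identity and the projection onto $u_i$, with weights $1-\delta$ and $\delta$. Expanding the tensor product and using $|f|\le1$,
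\begin{equation}\label{eq:flat}
\Lambda=\E_{S\sim_\delta[n]}\ \E_{z\sim\pi^{\bar S}}\Big|\Big\langle f_{\bar S\to z},\bigotimes_{i\in S}u_i\Big\rangle\Big|^2
\le\E_{S\sim_\delta[n]}\prod_{i\in S}\|u_i\|_1^2=\prod_{i=1}^n(1-\delta t_i).
\end{equation}
Next, writing $v=Q_{u_i}v+\ip v{u_i}u_i$ shows that $\|Q_{P_i}v\|_2\le\|Q_{u_i}v\|_2+\sqrt{t_i}\,\|v\|_2$ for all $v\in V$. Thus $Q_{P_i}\preceq2Q_{u_i}+2t_i\Id$, and
\[
\Id-\frac\delta4Q_{P_i}\succeq\frac12(\Id-\delta Q_{u_i})+\frac12(1-\delta t_i)\Id\succeq(1-\delta t_i)(\Id-\delta Q_{u_i}).
\]
The last step holds because each of the two operators being averaged dominates the right-hand side. Finally, multiplication by $P_i$ is a unitary map taking $\mathbf 1$ to $P_i$. Hence, by~\eqref{eq:tensor} and~\eqref{eq:flat},
\[
\stab_{1-\delta/4}(f\bar P)=\Big\langle\Big(\bigotimes_i\big(\Id-\tfrac\delta4Q_{P_i}\big)\Big)f,\ f\Big\rangle\ge\Lambda\prod_i(1-\delta t_i)\ge\Lambda^2.\qedhere
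\]
\end{proof}

\begin{corollary}\label{cor:bounded}
Let $0<s\le1/2$, let $f\colon\Sigma^n\to\bbC$ be $1$-bounded with $\swap_s(f)\ge\gamma>0$, and put $\tau=s\gamma^3/64$. Then there is a unimodular product function $P$ such that:
\begin{enumerate}
\item $\stab_{1-\tau}(f\bar P)\ge\gamma^2/4$;
\item $|\ip f{L\cdot P}|\ge\gamma/3$ for some $L$ with $\|L\|_2=1$ and degree at most $d=\lceil\tau^{-1}\ln(8/\gamma^2)\rceil$.
\end{enumerate}
\end{corollary}

\begin{proof}
The first item is Theorem~\ref{thm:swap} followed by Lemma~\ref{lem:round}. For the second, let $F=f\bar P$ and $F^{\le d}=\sum_{k\le d}F^{=k}$. Then
\[
\gamma^2/4\le\stab_{1-\tau}(F)\le\|F^{\le d}\|_2^2+e^{-\tau d}\le\|F^{\le d}\|_2^2+\gamma^2/8.
\]
For $L=F^{\le d}/\|F^{\le d}\|_2$ we obtain $\ip f{L\cdot P}=\ip FL=\|F^{\le d}\|_2\ge\gamma/\sqrt8\ge\gamma/3$.
\end{proof}

\section{Proofs of the Main Results}\label{sec:final}

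\subsection{Proof of Theorem~\ref{thm:global}}

We may assume that $\alpha\le1/2$, and necessarily $\eps\le1$. By Theorem~\ref{thm:toswap}, Corollary~\ref{cor:bounded} applies with
\[
s=\alpha^2/4,\qquad\gamma=\eps^{C_0},\qquad\tau=\alpha^2\eps^{3C_0}/256.
\]
If $C$ is large enough in terms of $\alpha$, then $d\le(2/\eps)^C$ and $\gamma/3\ge(\eps/2)^C$. The theorem is now the second item of the corollary.\qed

\subsection{Proof of Theorem~\ref{thm:local}}

Keep $\gamma$, $\tau$ and $P$ from the previous proof, and let $F=f\bar P$. Take $C=C(\alpha)$ large enough that $(\eps/2)^C\le\alpha\tau$, so that $\delta\le\alpha\tau$. Then $\nu$ is a distribution, since $\pi(a)\ge\alpha>\delta$ for all $a$.

Consider the pair $(x,x')\in\Sigma^2$ that is one common sample from $\nu$ with probability $1-\delta$, and two independent samples from $U$ otherwise. Both of its marginals are $\pi$. Its operator $A$ satisfies
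\[
\ip{A\phi}\phi=\|\phi\|_2^2-\delta\Var_U(\phi)\ge\|\phi\|_2^2-\frac\delta\alpha\Var_\pi(\phi),
\]
because $U\le\pi/\alpha$ pointwise. Hence $A\succeq T_{1-\tau}$. The absolute value in the statement of the theorem is $Z=|\E_{x\sim U^{\bar I}}F_{I\to z}(x)|\in[0,1]$. By~\eqref{eq:tensor} and the first item of Corollary~\ref{cor:bounded},
\[
\E_{I,z}Z\ge\E_{I,z}Z^2=\ip{A^{\otimes n}F}F\ge\stab_{1-\tau}(F)\ge\gamma^2/4\ge2\delta.
\]
As $\E Z\le\delta+\Pr[Z\ge\delta]$, we conclude that $\Pr[Z\ge\delta]\ge\delta$.\qed

\subsection{Proof of Theorem~\ref{thm:sum}}

Let $\pi$ be uniform. The test accepts with probability $\frac1p\sum_{j\in\F_p}\swap_{1/2}(\omega^{jf})$, and the term $j=0$ contributes $1/p$. Hence $\swap_{1/2}(\omega^{jf})\ge\eps$ for some $j\ne0$. Apply Corollary~\ref{cor:bounded} with $s=1/2$ and $\gamma=\eps$.\qed

{\small
\begin{thebibliography}{BKLM24}

\bibitem[BH16]{BH}
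F.~G.~S.~L. Brand\~ao and A.~W. Harrow.
Product-state approximations to quantum states.
\emph{Communications in Mathematical Physics}, 342, 2016.

\bibitem[BJW26]{BJW}
J.~Beckey, F.~G. Jeronimo and P.~Wu.
An optimal analysis of the product test.
arXiv:2607.21477, 2026.

\bibitem[BKLM24]{BKLM}
A.~Bhangale, S.~Khot, Y.~P. Liu and D.~Minzer.
On approximability of satisfiable $k$-CSPs: VI.
arXiv:2411.15133, 2024.

\bibitem[BKM22]{BKM1}
A.~Bhangale, S.~Khot and D.~Minzer.
On approximability of satisfiable $k$-CSPs: I.
In \emph{STOC}, 2022.

\bibitem[BKM23a]{BKM2}
A.~Bhangale, S.~Khot and D.~Minzer.
On approximability of satisfiable $k$-CSPs: II.
In \emph{STOC}, 2023.

\bibitem[BKM23b]{BKM4}
A.~Bhangale, S.~Khot and D.~Minzer.
On approximability of satisfiable $k$-CSPs: IV.
arXiv:2307.16248, 2023.

\bibitem[HM13]{HM}
A.~W. Harrow and A.~Montanaro.
Testing product states, quantum Merlin--Arthur games and tensor optimization.
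\emph{Journal of the ACM}, 60(1), 2013.

\bibitem[Min26]{Min}
D.~Minzer.
The lens of Abelian embeddings.
arXiv:2602.22183, 2026.

\bibitem[Mos10]{Mos}
E.~Mossel.
Gaussian bounds for noise correlation of functions.
\emph{Geometric and Functional Analysis}, 19(6), 2010.

\bibitem[O'D14]{OD}
R.~O'Donnell.
\emph{Analysis of Boolean Functions}.
Cambridge University Press, 2014.

\bibitem[SW22]{SW}
M.~Soleimanifar and J.~Wright.
Testing matrix product states.
In \emph{SODA}, 2022.

\end{thebibliography}
}

\end{document}
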